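\documentclass[oneside]{amsart}
\usepackage{amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{hyp}{Property (Conv)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\bH}{\mathbb H}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sZ}{\mathcal Z}
\newcommand{\sF}{\mathcal F}
\newcommand{\sR}{\mathcal R}
\newcommand{\sT}{\mathcal T}
\newcommand{\Kac}{\mathsf K}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\eps}{\varepsilon}

\title[Boundary local fields and the Benoit \& Saint-Aubin PDEs]{Boundary local fields of critical random-cluster models and the Benoit \& Saint-Aubin PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the scaling limits of all local boundary fields, with any number $s$ of legs, in the critical FK-Ising model. The finite scaling dimensions are exactly $h_{1,s+1}+n$, with multiplicities $\pp(n)-\pp(n-s-1)$. The renormalized fields converge to the Virasoro descendants of one primary field, and the Benoit \& Saint-Aubin singular vector generates all relations among them. In particular, probabilities of boundary arm events converge to solutions of the Benoit \& Saint-Aubin PDEs of arbitrary order. The proof applies to every cluster weight $q\in[1,4)$ for which multiple interfaces and their connection probabilities have the conjectured limits.
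\end{abstract}

\maketitle

\section{Introduction}

Conformal field theory (CFT) predicts that every local observable of a critical planar lattice model converges, after renormalization, to a field of a CFT, and that every field arises in this way. The limits should thus form representations of the Virasoro algebra, whose singular vectors give partial differential equations (PDEs) for correlation functions \cite{BPZ}. For the Ising model, this prediction is formulated in \cite{GHP,HKV}. For the discrete Gaussian free field, it is proved in \cite{ABK}. These works use discrete complex analysis and the free field structure of the models.

In a loop model, a boundary field may emit any number $s$ of interfaces, called legs. The fields with $s$ legs are expected to form the Kac module $\Kac_s$, which is the quotient of the Verma module of weight $h_{1,s+1}$ by the singular vector of Benoit and Saint-Aubin \cite{BSA}; see \cite{PS,MRR}. In the continuum, such modules appear among the local martingales of Schramm-Loewner evolutions (SLE) \cite{BB,Kyt,Kyt2}, and the higher order PDEs appear by fusion \cite{Dub2}.

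For irrational SLE parameter $\kappa$, Peltola \cite{Pel} constructed solutions of these PDEs indexed by link patterns, and predicted that they give the probabilities of boundary arm events. Results of this type are known for spanning trees \cite{KLPR} and the metric graph free field \cite{LiuWu}, where the discrete probabilities have exact formulas. Third order equations for conformal loop ensembles are treated in \cite{Cai}.

In this article, we prove the prediction for arm events in the FK-Ising model, as the lowest level of a complete description of its local boundary fields. The argument is not specific to that model. Its only inputs from the lattice are positive association, crossing estimates and the convergence of interfaces. It needs no rate of convergence.

\subsection{Description of the main results}

Consider the critical random-cluster model on the square lattice with cluster weight $q\in[1,4)$. Define $\kappa\in(4,6]$ by $\sqrt q=-2\cos(4\pi/\kappa)$, and write
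\[
h_s=h_{1,s+1}=\frac{s(2s+4-\kappa)}{2\kappa}.
\]
We use one property of the scaling limit, called (Conv) and stated in Section~\ref{sec:conv}: in polygons, the interfaces and their connection probabilities converge to those of multiple $\mathrm{SLE}_\kappa$. Feng, Peltola and Wu \cite{FPW} proved it for $q=2$ and conjectured it for all $q\in[1,4)$. \emph{Our results are therefore unconditional for $q=2$, and conditional on (Conv) for other $q$.} The preprint \cite{OAI} establishes convergence of a single interface in Jordan domains for all these $q$. We do not derive (Conv) from it.

\subsubsection{\textbf{Scaling dimensions}}
A local field with $s$ legs is an arbitrary real function $O$ of finitely many edges near a boundary point from which $s$ interfaces emerge. Its scaling dimension $\Delta(O)$ measures the decay of its largest correlation with what can be observed outside a large box, connectivities included (Section~\ref{sec:fields}). Since $O$ may change sign, cancellations can make $\Delta(O)$ large. Let $\pp(n)$ be the number of partitions of $n$, with $\pp(n)=0$ for $n<0$.

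\begin{thm*}[Theorem~\ref{thm:dim}]
Every local field with $s$ legs has a scaling dimension, which belongs to $(h_s+\bZ_{\ge0})\cup\{\infty\}$. The fields of dimension at least $h_s+n$, modulo those of larger dimension, form a vector space of dimension
\[
\pp(n)-\pp(n-s-1).
\]
\end{thm*}

This is the dimension of the level $n$ subspace $\Kac_s[n]$ of $\Kac_s$, also when $\Kac_s$ is reducible. For instance, for $q=2$ and $s=0$ there are four fields of dimension six, whereas the vacuum module of the Ising minimal model has three.

\subsubsection{\textbf{Convergence of correlation functions}}
Place fields with $s_1,\dots,s_p$ legs at boundary points $x_1<\dots<x_p$ of the half-plane of mesh $\delta$, and require the legs to be joined according to a link pattern $\omega$.

\begin{thm*}[Theorem~\ref{thm:corr}]
For every $v\in\Kac_s[n]$ there is a linear combination $\Phi_\delta(v)$ of finitely many fixed local fields, with coefficients of size at most $\delta^{-(h_s-h_{\bar s}+n)+o(1)}$, where $\bar s=s \bmod 2$, such that
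\[
\big\langle \Phi_\delta(v_1)(x_1)\cdots\Phi_\delta(v_p)(x_p)\big\rangle^\delta_\omega
\;\longrightarrow\;\frac{q^{\ell(\omega)/2}}{G(x)}\,F_\omega(v_1,\dots,v_p;x).
\]
Here $\ell(\omega)$ is a loop count, $G$ is the partition function of the underlying boundary condition, and $F_\omega$ is the correlation function of the Virasoro descendants $v_i$.
\end{thm*}

Conversely, every local field of finite dimension equals $\Phi_\delta(v)$ for some $v$ depending on $\delta$, if the fixed fields are chosen suitably. We do not show that the renormalization can be taken to be a pure power of $\delta$.

\subsubsection{\textbf{Application to boundary arm events}}

\begin{cor*}[Corollary~\ref{cor:arms}]
The probability that the interfaces from $x_1,\dots,x_p$ form the pattern $\omega$, divided by one normalizing factor for each point, converges to $q^{\ell(\omega)/2}F_\omega(x)/G(x)$. The function $F_\omega$ is non-zero and solves the Benoit \& Saint-Aubin PDEs of orders $s_1+1,\dots,s_p+1$. For irrational $\kappa$, it is a multiple of the solution constructed in \cite{Pel}.
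\end{cor*}

\subsection{Organization}

Section~\ref{sec:prelim} contains the definitions and the results that we quote. In Section~\ref{sec:cont}, we expand continuum partition functions with values in $\Kac_s$. In Section~\ref{sec:RN}, we show that they are limits of lattice Radon--Nikodym derivatives. The main results are proved in Section~\ref{sec:main}. There we approximate the lattice transfer operator of a half-annulus by an operator of finite rank, and iterate over scales. The iteration follows the Poincar\'e--Perron theorem for difference equations and the three annuli method of geometric analysis \cite{Sim}. Appendix~\ref{app} concerns Fock modules.

\section{Preliminaries: The loop model and pure partition functions}\label{sec:prelim}

In this section, we define the local fields and collect the known results used later. Throughout,
\[
\nu=\sqrt q,\qquad \theta=4/\kappa\in[\tfrac23,1),\qquad c=13-6\theta-6/\theta,\qquad h=h_1,\qquad e_s=h_s-h_{\bar s}\ge0 .
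\]
Note that $h_s=sh+\theta s(s-1)/4$. We write $B_r=[-r,r]\times[0,r]$ and $V(\xi)=\prod_{a<b}(\xi_b-\xi_a)$.

\subsection{The loop model}

Tile the plane by unit squares with corners in $\bZ^2$, and call the corners alternately primal and dual. The midpoints of the sides are called ports. Each tile carries one of the two non-crossing pairings of its ports. Equivalently, either its primal or its dual diagonal is open.

A lattice polygon is a simply connected union of tiles, possibly slit, with an even number of marked boundary ports. Its other boundary ports are joined in consecutive pairs. A \emph{wiring} is a planar pairing $\gamma$ of the marked ports, drawn outside the polygon. Giving each configuration the weight $\nu^{\#\text{loops}}$ defines the critical random-cluster model, with boundary arcs alternately wired and free. It has the domain Markov property and is monotone in the boundary condition.

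\subsection{Local fields}\label{sec:fields}

Fix $s\ge0$. In the upper half-plane $\bH$, call the boundary ports $\frac12,\dots,s-\frac12$ \emph{legs}, and join the other boundary ports in consecutive pairs. To define the measure, join also the legs in consecutive pairs from the left, leaving $\bar s$ marked ports. These auxiliary connections are ignored when we follow the strands from the legs. Let $\phi$ be the limit of the corresponding measures in large boxes. It exists by Lemma~\ref{lem:mix} below.

Let $\pi_r$ be the pairing of the legs and the strands leaving $B_r$ induced by the tiles in $B_r$. We set $\pi_r=\dagger$ if two legs are paired. The Markov property shows that $(\pi_r)$ is a Markov chain, absorbed at $\dagger$.

A \emph{local field with $s$ legs} is a real function $O$ of finitely many tiles. If these lie in $B_r$, put
\[
|O|_r=\sum_{\pi\neq\dagger}\big|\phi[O;\pi_r=\pi]\big|,\qquad\qquad
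\Delta(O)=h_{\bar s}-\lim_{r\to\infty}\frac{\log|O|_r}{\log r}.
\]
The seminorm $|O|_r$ is non-increasing in $r$. The term $h_{\bar s}$ is a convention, which accounts for the marked port already present in $\phi$.

Next, let $x_1<\dots<x_p$, and let $s_1+\dots+s_p$ be even. Choose integers $x_i^\delta=x_i/\delta+O(1)$ with $x^\delta_{i+1}-x_i^\delta-s_i$ even, and place $s_i$ legs at $x_i^\delta$ as above. Wire the remaining marked ports in consecutive pairs, and call the resulting measure $\phi_x$. A planar pairing $\omega$ of all legs is \emph{admissible} if it joins no two legs at the same point. These are the link patterns without defects of \cite{Pel}. With $O_i$ translated to $x_i^\delta$, we define
\[
\langle O_1(x_1)\cdots O_p(x_p)\rangle_\omega^\delta=\phi_x\big[O_1\cdots O_p;\ \text{the strands pair the legs as in }\omega\big].
\]
We denote by $\ell(\omega)$ the number of loops formed by $\omega$, the auxiliary connections and the wiring.

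\subsection{States and tests}

A \emph{state} $\sigma=(A,\xi,\beta)$ with $s$ legs consists of a bounded hull $A\subset\bH$, of $K$ marked prime ends of $\bH\setminus A$, and of a planar pairing $\beta$ of $K-s$ of them. The pairs are called caps, and no cap may enclose an unpaired point. We record the marked points by their images $\xi_1<\dots<\xi_K$ under the conformal map $g_A\colon\bH\setminus A\to\bH$ with $g_A(z)=z+O(1/z)$. States carry the Carath\'eodory topology.

The \emph{closure} $\bar\sigma$ is the state with $\bar s$ legs obtained by joining the unpaired points in consecutive pairs from the left. The state $\sigma_0$ has empty hull and $\bar s$ marked points at the origin.

A \emph{test} $\tau$ consists of a bounded simply connected domain $\Omega\subset\bH$ which agrees with $\bH$ near the origin, of marked boundary points away from the origin, and of a wiring of these points and that of $\sigma_0$. For a lattice test, $\phi_\tau$ is the corresponding measure.

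For lattice polygons, states and tests, \emph{convergence} means close-Carath\'eodory convergence as in \cite{FPW}, to a limit with locally connected boundary and distinct marked points. Closeness is a condition of accessibility for the marked points. It is automatic below, where each marked point lies on a side of a macroscopic rectangle contained in the domain.

\subsection{Consequences of crossing estimates}

For $q<4$, a quad of bounded extremal distance is crossed with probability bounded below, for all boundary conditions \cite[Theorem~1.2]{DMT}. We quote two standard consequences; see \cite[Sections~2 and~3]{DM}. They are written there for full annuli, and with the estimate of \cite{DMT} the proofs apply to half-annuli.

\begin{lem}[Mixing]\label{lem:mix}
Let $R\geq2r$. Let $Z(\varsigma,\zeta)$ be the partition function of $B_R\setminus B_r$, with no marked ports on the real axis and with planar boundary conditions $\varsigma$ inside and $\zeta$ outside. There are $C,C'>0$ such that, for all choices,
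\[
Z(\varsigma,\zeta)\,Z(\varsigma',\zeta')\le\big(1+C(r/R)^{C'}\big)\,Z(\varsigma,\zeta')\,Z(\varsigma',\zeta).
\]
\end{lem}

Reveal the tiles of $B_\rho$, and follow every strand leaving $B_\rho$ until it returns or exits $B_{2\rho}$. Reveal also the regions cut off from infinity. What remains is a \emph{flower domain} in the sense of \cite{DM}. Unless two legs have been joined, the revealed part is a lattice state, whose marked points are the tips of the strands on $\partial B_{2\rho}$. In the same way, exploring from the outside of $B_\rho$ down to $B_{\rho/2}$ produces a lattice test.

\begin{lem}[Good flowers]\label{lem:flower}
Let $\eta>0$. One can declare some configurations of the explored half-annulus good, so that the following holds. For large $\rho$, given all tiles outside the half-annulus, it is good with probability at least $1-\eta$. Every sequence of good flowers with $\rho\to\infty$, rescaled by $1/\rho$, has a convergent subsequence.
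\end{lem}

Here, good means that the tips are macroscopically separated from each other and from the corners, as in \cite[Section~3]{DM}, and that the explored strands lie in a fixed compact family of curve collections \cite{AB}.

\subsection{Pure partition functions}

The pure partition functions $\sZ_\alpha(\xi_1,\dots,\xi_{2k})$ are indexed by planar pairings $\alpha$. They have the following properties \cite{FK3,FK4,Wu,FLPW}.

\begin{description}
\item[(Z1)] They are smooth, positive and M\"obius covariant with weight $h$. For all $a$,
\[
\Big(\partial_a^2+\theta\sum_{b\ne a}\Big[\frac{\partial_b}{\xi_b-\xi_a}-\frac{h}{(\xi_b-\xi_a)^2}\Big]\Big)\sZ_\alpha=0 .
\]
\item[(Z2)] With $u=\xi_{j+1}-\xi_j$, we have $\sZ_\alpha=u^{-2h}X+u^{\theta/2}Y$, where $X$ and $Y$ are holomorphic near $u=0$ \cite[Theorem~2]{FK4}. If $\{j,j+1\}\notin\alpha$, then $X=0$. Otherwise $X|_{u=0}$ is the pure partition function with this link removed.
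\item[(Z3)] Sum $\sZ_\alpha$ over all $\alpha$ which give a fixed pairing when $j$ and $j+1$ are joined by a cap, with a factor $\nu$ if the cap closes a loop. This sum has $Y=0$ \cite[Section~IV]{FK4}.
\end{description}

For generic $\kappa$, the sum in (Z3) is a combination of Coulomb gas integrals with a contour from $\xi_j$ to $\xi_{j+1}$; other values follow by continuity.

By (Z1), the derivatives of $\sZ_\alpha$ of order at most one in each variable satisfy a closed linear first order system. Its coefficients are rational, with poles only on the diagonals. Hence $\sZ_\alpha$ continues analytically along every path of distinct complex points.

\subsection{Convergence of interfaces}\label{sec:conv}

For a wiring $\gamma$, put $G_\gamma=\sum_\alpha\nu^{\ell(\alpha,\gamma)}\sZ_\alpha$, where $\ell(\alpha,\gamma)$ counts the loops formed by $\alpha$ and $\gamma$.

\begin{hyp}
Let lattice polygons with wiring $\gamma$ converge to a bounded polygon, and map the limit conformally onto $\bH$. Then the probability of the pairing $\alpha$ converges to $\nu^{\ell(\alpha,\gamma)}\sZ_\alpha/G_\gamma$. Moreover, the interface from the $j$th marked point, up to the swallowing of a neighboring marked point, converges in law to the Loewner chain with $dW=\sqrt\kappa\,dB+\kappa\,\partial_j\log G_\gamma\,dt$.
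\end{hyp}

For $q=2$, this is the main result of \cite{FPW}. We use it from Section~\ref{sec:RN} on.

\subsection{Kac modules}

Let $\nn$ be the span of the Virasoro generators $L_{-n}$, $n\geq1$, and grade $U(\nn)$ by level. The Verma module with central charge $c$ and weight $h_s$ is $U(\nn)$ as an $\nn$-module. It has a singular vector $\chi_s$ at level $s+1$, computed in \cite{BSA}. The Kac module is $\Kac_s=U(\nn)/U(\nn)\chi_s$, and we denote its generator by $\mathbf 1_s$. Thus $\dim\Kac_s[n]=\pp(n)-\pp(n-s-1)$. We fix a Euclidean norm on $\Kac_s$ for which the levels are orthogonal.

\section{Expansions of partition functions in Kac modules}\label{sec:cont}

In this section, we attach to every state a series in $\Kac_s$, which describes the state as seen from far away. The lattice plays no role here, and $\kappa$ may be rational.

\subsection{Frames}

A \emph{frame} $\tau=(\psi_1,\dots,\psi_p;y)$ consists of real, increasing, univalent maps $\psi_i$ of a neighborhood of $0$ with disjoint images, and of real points $y_k$ outside the images. We use two kinds of frames. A test gives one with $p=1$, where $\psi$ maps $\Omega$ conformally onto $\bH$ and $y$ lists the images of the marked points. Points $x_1<\dots<x_p$ give the frame $\psi_i(z)=x_i+z$, which we denote by $x$.

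For real $w$ near $0$, let $f(\zeta)=\psi_i'(w)^2/(\zeta-\psi_i(w))$, and vary the frame by
\[
\dot y_k=f(y_k),\qquad \dot\psi_j(z)=f(\psi_j(z))-\delta_{ij}\,\frac{\psi_i'(z)}{z-w}.
\]
For a translation invariant function $\Psi$ of the frame, and with $S$ the Schwarzian derivative, put
\[
T_i(w)\Psi=\dot\Psi+\Big(h\sum_kf'(y_k)-\frac c{12}S\psi_i(w)\Big)\Psi=-\sum_{n\ge2}w^{n-2}L^{(i)}_{-n}\Psi .
\]
Let $L_{-1}^{(i)}$ be the derivative along $\dot\psi_i=\psi_i'$. These are the usual operators of Virasoro uniformization, and they form $p$ commuting representations of $\nn$ \cite{BB,Kyt,Dub1}. For $p=1$ and $\psi=\mathrm{id}$, they reduce to
\begin{equation}\label{eq:flat}
L_{-n}=-\sum_k\big(y_k^{1-n}\partial_{y_k}+(1-n)h\,y_k^{-n}\big).
\end{equation}

Let $\sigma_1,\dots,\sigma_p$ be states with $s_1,\dots,s_p$ legs. Let $\omega$ be a planar pairing of the legs and the points $y_k$ which joins no two legs of the same state. If all hulls are empty, we set
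\[
\sZ_\omega(\sigma_1,\dots,\sigma_p;\tau)=\prod_{i,a}\psi_i'(\xi^i_a)^h\;\sum_\alpha\nu^{\ell}\,\sZ_\alpha\big(\psi_1(\xi^1),\dots,\psi_p(\xi^p),y\big).
\]
The sum is over those $\alpha$ which give $\omega$ when glued to the caps, and $\ell$ is the number of loops closed by the gluing. By (Z1) and the change of coordinates in \cite[Section~5]{LSW}, the points $\xi=\xi^i$ satisfy
\begin{equation}\label{eq:bpz}
\Big(\partial_a^2+\theta\sum_{b\ne a}\Big[\frac{\partial_b}{\xi_b-\xi_a}-\frac{h}{(\xi_b-\xi_a)^2}\Big]+\theta\,T_i(\xi_a)\Big)\sZ_\omega=0,\qquad \sum_a\partial_a\sZ_\omega=L_{-1}^{(i)}\sZ_\omega .
\end{equation}

Next, let $(A_t)$ be a Loewner chain in the $i$th chart, with driving function $W$, and put $\tilde g_t=g_{\psi_i(A_t)}$. Define the frame $\tau_t$ by $\psi_{i,t}=\tilde g_t\circ\psi_i\circ g_{A_t}^{-1}$, and by applying $\tilde g_t$ to the other maps and to $y$. Set
\[
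(A_t\cdot\Psi)(\tau)=\exp\Big(-\frac c6\int_0^tS\psi_{i,t'}(W_{t'})\,dt'\Big)\prod_k\tilde g_t'(y_k)^h\;\Psi(\tau_t).
\]
By Loewner's equation,
\begin{equation}\label{eq:flow}
\frac{d}{dt}\,A_t\cdot\Psi=2\,A_t\cdot\big(T_i(W_t)\Psi\big).
\end{equation}
When $\psi_i$ uniformizes a subdomain of $\bH$, as it does for our frames, the exponent is $c/2$ times the mass of the Brownian loops in $\bH$ which meet $A_t$ and leave the subdomain \cite{LW}. The operation therefore depends only on the hull, and it extends by continuity to all hulls. For general states, we define $\sZ_\omega$ by applying $A_1,\dots,A_p$ to the function for empty hulls.

\begin{thm}\label{thm:ope}\
\begin{description}
\item[(a)] For states without hulls or caps, the limit
\[
F_\omega(\tau)=\lim_{\xi^1,\dots,\xi^p\to0}\sZ_\omega\Big/\prod_iV(\xi^i)^{\theta/2}
\]
exists, is analytic and not identically zero, and satisfies $\chi_{s_i}^{(i)}F_\omega=0$ for all $i$. Hence
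\[
F_\omega(P_1\mathbf 1_{s_1},\dots,P_p\mathbf 1_{s_p};\tau):=P_1^{(1)}\cdots P_p^{(p)}F_\omega(\tau)
\]
is a multilinear form on $\Kac_{s_1}\times\dots\times\Kac_{s_p}$.
\item[(b)] The functionals $F_\omega(\,\cdot\,;\tau)$, over all tests $\tau$ and all $\omega$, separate the points of $\Kac_s$.
\item[(c)] There are vectors $a_n(\sigma)\in\Kac_s[n]$, continuous in $\sigma$, such that for every $N$, as $\eps_1,\dots,\eps_p\to0$,
\begin{multline*}
\prod_i\eps_i^{K_ih-h_{s_i}}\;\sZ_\omega(\eps_1\sigma_1,\dots,\eps_p\sigma_p;\tau)\\
=\sum_{n_1,\dots,n_p\le N}\eps_1^{n_1}\cdots\eps_p^{n_p}\,F_\omega\big(a_{n_1}(\sigma_1),\dots,a_{n_p}(\sigma_p);\tau\big)+O\Big(\sum_i\eps_i^{N+1}\Big),
\end{multline*}
uniformly on compact sets of states and frames.
\item[(d)] The vectors $\sum_{n\le N}a_n(\sigma)$ span $\Kac_s^{\le N}=\bigoplus_{n\le N}\Kac_s[n]$.
\end{description}
\end{thm}

The proof occupies the rest of the section. We write it for one chart. The recursions below do not involve $\omega$ or the other charts, so for general $p$ they are applied in each chart, with the same coefficients.

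\subsection{Fusion: proof of (a)}

Let $H=\sZ_\omega/V(\xi)^{\theta/2}$, with $\xi=(\xi_1,\dots,\xi_s)$. Conjugating \eqref{eq:bpz} gives
\begin{equation}\label{eq:dunkl}
\Big(\partial_a^2+\theta\sum_{b\neq a}\frac{\partial_a-\partial_b}{\xi_a-\xi_b}\Big)H=\theta\sum_{k\ge2}\xi_a^{k-2}L_{-k}H,\qquad\sum_a\partial_aH=L_{-1}H .
\end{equation}
Since $\omega$ joins no two legs, (Z2) shows that $H$ is holomorphic across $u=\xi_{j+1}-\xi_j=0$. The difference of $H$ and its image under $\xi_j\leftrightarrow\xi_{j+1}$ solves \eqref{eq:dunkl} and vanishes at $u=0$. A leading power $u^m$ of this difference would satisfy $m(m-1+2\theta)=0$, so the difference is zero.

Thus $H$ is invariant under the generators of the braid group. It is therefore a single-valued symmetric function of $s$ distinct points in any disc that avoids the other points. Its polar part along each diagonal vanishes on an open set, and hence identically. By Hartogs' theorem, $H$ is holomorphic on the whole polydisc. In particular, $F_\omega=H(0)$ exists.

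Let $\sT_a=\partial_a+\theta\sum_{b\ne a}(\xi_a-\xi_b)^{-1}(1-(ab))$ be the Dunkl operators. They commute, and the pairing $(P,Q)\mapsto P(\sT)Q(0)$ is non-degenerate in each degree, because $\theta>0$ \cite{DX}. The left sides in \eqref{eq:dunkl} are $\sT_a^2H$ and $\sum_a\sT_aH$.

We claim that the Taylor coefficients of $H$ of degree $n$ lie in $U(\nn)_nF_\omega$. They are linear combinations of the numbers $P(\sT)H(0)$, with $P$ symmetric and homogeneous of degree $n$. For $n>0$, such a $P$ is a polynomial in power sums, so that
\[
P=R_0\sum_a\xi_a+\sum_aR_a\,\xi_a^2 .
\]
By \eqref{eq:dunkl}, the number $P(\sT)H(0)$ is then a sum of operators $L_{-k}$ applied to Taylor coefficients of degree $n-k$. The claim follows by induction. If $F_\omega$ were identically zero, then so would be $H$, contrary to (Z1).

For $P=(\sum_a\xi_a)^{s+1}$ we may take $R_0=0$, since every monomial of $P$ contains a square. We obtain a relation
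\begin{equation}\label{eq:Q}
QF_\omega=0,\qquad Q\in L_{-1}^{s+1}+\sum_{k\ge2}L_{-k}\,U(\nn)_{s+1-k},
\end{equation}
where $Q\neq0$ depends only on $s$ and $\theta$. The next subsection shows that $Q$ is a multiple of $\chi_s$, which completes the proof of (a).

\subsection{Absence of other relations: proof of (b)}

Let $P\in U(\nn)$ annihilate $F_\omega$ for all tests and all $\omega$. By continuity, the same holds for frames with $\psi=\mathrm{id}$, where $P$ acts by \eqref{eq:flat}. Let $m=s+M$, and let $\omega$ be the rainbow pairing of $2m$ points.

Send the last $m$ points to infinity by a common dilation, and apply the previous subsection to them after an inversion. After normalization, $\sZ_\omega$ converges to a non-zero function $V(t)^{\theta/2}H_\infty(t)$ of the first $m$ points $t$. Applying the same subsection to these points shows that $H_\infty$ is entire. By scale covariance, it is homogeneous of degree $h_m-mh-\theta m(m-1)/4=0$, so it is a non-zero constant.

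The contribution of the last $m$ points to \eqref{eq:flat} vanishes in this limit. Hence $P$ annihilates
\[
\Psi_M(y)=V(y)^{\theta/2}\prod_{k=1}^My_k^{s\theta/2}.
\]
On products of $\Psi_M$ with polynomials in $t_j=\sum_ky_k^{-j}$, the operators \eqref{eq:flat} act by
\begin{equation}\label{eq:fock}
L_{-n}=\sum_{j\ge1}j\,t_{j+n}\,\partial_{t_j}+\frac\theta4\sum_{j=1}^{n-1}t_jt_{n-j}+\frac{(n-1)(\theta-1)-s\theta}{2}\,t_n .
\end{equation}
Since $M$ is arbitrary, the $t_j$ may be treated as independent variables. Lemma~\ref{lem:fock} now gives $P\in U(\nn)\chi_s$. This proves (b), and identifies $Q$ in \eqref{eq:Q}.

\subsection{Caps and hulls: proof of (c) and (d)}

First let the hull be empty. We show by induction on the number of caps that $\eps^{Kh-h_s}\sZ_\omega(\eps\sigma;\tau)$ is holomorphic at $\eps=0$, with $n$th Taylor coefficient $F_\omega(a_n(\sigma);\tau)$, where $a_n$ is analytic in $\xi$. The case without caps was treated above.

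Let $\{j,j+1\}$ be a cap, let $\hat\sigma$ be the state without it, and put $u=\xi_{j+1}-\xi_j$. By (Z2) and (Z3),
\[
\sZ_\omega(\sigma;\tau)=u^{-2h}\sum_{m\ge0}u^mX_m,\qquad X_0=\nu\,\sZ_\omega(\hat\sigma;\tau).
\]
Equation \eqref{eq:bpz} at $\xi_{j+1}$ expresses $m(m+1-2\theta)X_m$ through $X_0,\dots,X_{m-1}$. The factor is non-zero, since $1<2\theta<2$. The operators involved are homogeneous if $L_{-k}$ is given degree $-k$ in $\xi$. By the induction hypothesis, each term $u^{m-2h}X_m$ therefore has the asserted form.

Fix finitely many frames and pairings, and a small circle of values of $\eps$. The function $u^{2h}\sZ_\omega$ remains holomorphic at $u=0$ when it is continued along this circle, so for small $u$ the series converges uniformly on the circle. Consequently $\eps^{Kh-h_s}\sZ_\omega(\eps\sigma;\tau)$ is single-valued, its Laurent coefficients of negative order vanish, and the $n$th one lies in the image of the finite-dimensional space $\Kac_s[n]$. These conditions are analytic in $\xi$, so they hold for all $\xi$. By (b), the vector $a_n(\sigma)$ is unique and independent of the chosen frames, once there are enough of them. This completes the induction.

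Now let $A$ be generated by a continuous driving function. For $\eps A$, the driving function is $O(\eps)$ and the total time is $O(\eps^2)$, with constants depending only on the size of $A$. Iterate the integral form of \eqref{eq:flow}, and expand $T(w)$ in $w$ by Taylor's formula. For $\Psi\in U(\nn)F_\omega$, this gives
\[
(\eps A)\cdot\Psi=\sum_{k\le N}\eps^k\,\Gamma_k(A)\Psi+O(\eps^{N+1}),\qquad\Gamma_k(A)\in U(\nn)_k,
\]
with uniform bounds. Combining this with the case of empty hulls proves the expansion in (c) for such $A$. Every hull is a Carath\'eodory limit of such hulls, and the bounds are uniform, so the expansion holds in general. By (b), its coefficients are unique, and hence continuous.

Finally, consider the span in (d). It is graded, by scaling, and it contains $\mathbf 1_s$. It is invariant under $\sum_k\Gamma_k(A)$, because removing two hulls in succession amounts to removing one. Differentiating in the capacity of a vertical slit at $w$ shows that it is invariant under $T(w)$, and thus under $L_{-n}$ for $n\ge2$. Translating the states gives invariance under $L_{-1}$. Hence the span is $\Kac_s^{\le N}$. \qed

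\section{Convergence of Radon--Nikodym derivatives}\label{sec:RN}

Property (Conv) concerns one polygon at a time. To add different states with signs, we must also compare their partition functions. In this section, we do so using monotonicity.

For a lattice state $\sigma$ with $\bar s$ legs and a lattice test $\tau$, let $Z(\sigma,\tau)$ be the partition function of $\Omega\setminus A$, wired by both. Its continuum counterpart is $\sZ(\sigma,\tau)=\sum_\omega\nu^{\ell(\omega)}\sZ_\omega(\sigma;\tau)$.

\begin{lem}\label{lem:cross}
Let $\sigma_k\to\sigma$ and $\sigma_k'\to\sigma'$ be lattice states with $\bar s$ legs and mesh tending to zero, lying strictly inside $B_1$. Let $\tau_k\to\tau$ and $\tau_k'\to\tau'$ be lattice tests which agree with $\bH$ and have no marked points in $B_8$. Put $R_k=Z(\,\cdot\,,\tau_k)/Z(\,\cdot\,,\tau_k')$ and $\sR=\sZ(\,\cdot\,,\tau)/\sZ(\,\cdot\,,\tau')$. Then
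\[
R_k(\sigma_k)/R_k(\sigma_k')\longrightarrow\sR(\sigma)/\sR(\sigma').
\]
\end{lem}

\begin{proof}
By duality, we may assume that the real axis is wired to the left of the states. By comparing both tests with a third one, we may assume that $\tau_k$ is the box $B_7$ with its three outer sides wired. By Lemma~\ref{lem:mix}, the ratios of $R_k$ over states in $B_3$ are bounded.

Explore the interface from a marked point of $\sigma_k$ up to a stopping time. Let $E$ be an event for the explored path on which it stays in $B_3$, and let $\tilde\sigma_k$ be the resulting state. Denote by $\mathbb P_k$ and $\mathbb P_k'$ its laws for the two tests. The weight of the path and of the regions it cuts off does not depend on the test. Therefore
\begin{equation}\label{eq:rn}
\mathbb P_k[E]\;R_k(\sigma_k)=\mathbb E_k'\big[R_k(\tilde\sigma_k);E\big].
\end{equation}

The limiting curves satisfy the same identity with $\sR$ in place of $R_k$. Indeed, by \eqref{eq:bpz} and \eqref{eq:flow}, the product of $\sZ(\tilde\sigma,\tau)$ with the factors $g_t'(\xi_b)^h$ at the other points of $\sigma$ is a local martingale for chordal $\mathrm{SLE}_\kappa$. Weighting by it gives the chain in (Conv), as in \cite[Section~5]{LSW}. The extra factors are the same for both tests. By (Z2), $\sR(\tilde\sigma)$ remains continuous when the tip swallows its partner in a cap, so we may stop at that time. Below, we stop when the curve hits the boundary. By the crossing estimate, the stopped discrete curves then converge as well. We choose the events $E$ to be continuity sets of the limit laws.

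\emph{Step 1: states with at most one marked point.} If there is none, add a cap on a short interval of length $\zeta$ in $(-2,-1)$. By Lemma~\ref{lem:mix} and (Z2), this changes $R_k$ and $\sR$ by factors that tend to one as $\zeta\to0$.

For an open path $\Gamma$ in $B_3$ from the negative to the positive axis, let $R_k(\Gamma)$ be the value on the state that is wired along $\Gamma$. If $\Gamma'$ lies outside $\Gamma$, then $R_k(\Gamma')/R_k(\Gamma)$ is the ratio, between the two tests, of the probabilities that all edges between the paths are open. As $\tau_k$ is wired, this ratio is at least one. In particular, $R_k(\partial B_u)$ increases with $u\in(2,3)$. Along a subsequence, $R_k(\partial B_u)/R_k(\sigma_k)$ converges to an increasing function $\varrho(u)$.

Start from the leftmost marked point. Let $E$ be the event that the curve stays in $B_{u+\eta}$, touches the axis within $\eta$ of $-u$, and then stays outside $B_{u-\eta}$ until it touches the positive axis, with no marked point swallowed earlier. This event has positive probability in the limit. On $E$, the state $\tilde\sigma_k$ is wired along a path between $\partial B_{u-\eta}$ and $\partial B_{u+\eta}$. Let $k\to\infty$ and then $\eta\to0$ in \eqref{eq:rn} and in its continuum version. At every continuity point of $\varrho$, we obtain $\varrho(u)=\sR(\partial B_u)/\sR(\sigma)$. The same holds for $\sigma'$, which proves the lemma in this case.

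\emph{Step 2: induction on the number of marked points.} We may take $\sigma'=\sigma_0$. Let $\{j,j+1\}$ be a cap of $\sigma$. Let $E$ be the event that the curve from the $j$th point swallows the next point while staying close to the arc between them. On $E$, the state $\tilde\sigma_k$ has two fewer marked points. In a Skorokhod coupling it converges almost surely, so by induction $R_k(\tilde\sigma_k)/R_k(\sigma_0)\to\sR(\tilde\sigma)/\sR(\sigma_0)$. Bounded convergence in \eqref{eq:rn} gives the claim for $\sigma$.
\end{proof}

For a state $\sigma$ with $s$ legs, define $m(\sigma)$ by $a_0(\bar\sigma)=m(\sigma)\mathbf 1_{\bar s}$. Put $G(\tau)=\sZ(\sigma_0,\tau)$. For the frame $x$, let $G(x)$ be the function $G_\gamma$ of the points with odd $s_i$, wired as in Section~\ref{sec:fields}, with $G=1$ if there are none. If a lattice state $\sigma$ is induced by a configuration on its hull, we also write $\sigma$ for the event that this configuration occurs.

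\begin{prop}\label{prop:rn}
We have $m(\sigma)>0$. Let $\tau$ be a test, with $p=1$, or the half-plane with points $x$. Along convergent lattice approximations, and for states that are small compared to the distances in $\tau$,
\begin{equation}\label{eq:rnlimit}
\frac{\phi_\tau[\sigma_1,\dots,\sigma_p,\ \text{pairing }\omega]}{\phi[\sigma_1]\cdots\phi[\sigma_p]}\;\longrightarrow\;\frac{\nu^{\ell(\omega)}\,\sZ_\omega(\sigma_1,\dots,\sigma_p;\tau)}{G(\tau)\,m(\sigma_1)\cdots m(\sigma_p)} .
\end{equation}
\end{prop}

\begin{proof}
Let $p=1$, and let $\tau'$ be the box $B_L$ with $\bar s$ marked points. Then $\phi_\tau[\sigma]/\phi_{\tau'}[\sigma]=R_k(\bar\sigma)/R_k(\sigma_0)$, which converges by Lemma~\ref{lem:cross}. As $L\to\infty$, we have $\phi_{\tau'}[\sigma]/\phi[\sigma]\to1$ uniformly, by Lemma~\ref{lem:mix}. Also $\sZ(\bar\sigma,\tau')/G(\tau')\to m(\sigma)$, by Theorem~\ref{thm:ope}(c). Hence
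\[
\phi_\tau[\sigma]/\phi[\sigma]\longrightarrow\sZ(\bar\sigma,\tau)\big/\big(G(\tau)\,m(\sigma)\big),
\]
and $m(\sigma)>0$ because the left side is bounded. It remains to multiply by the conditional probability of $\omega$, whose limit is given by (Conv).

For the half-plane, cut it off at a large distance, using Lemma~\ref{lem:mix}. Then condition on $\sigma_1,\dots,\sigma_p$ one at a time, and regard the earlier ones as part of the test. The limits telescope to \eqref{eq:rnlimit}.
\end{proof}

\section{Scaling limits of local fields}\label{sec:main}

We now state and prove the main results. In this section, $q=2$, or $q\in[1,4)$ is any cluster weight for which (Conv) holds. Let $\sF_s^n$ be the space of local fields with $s$ legs and $\Delta(O)\ge h_s+n$.

\begin{thm}\label{thm:dim}
For every local field $O$ with $s$ legs, the limit $\Delta(O)$ exists and lies in $(h_s+\bZ_{\ge0})\cup\{\infty\}$. Moreover,
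\[
\dim\sF_s^n/\sF_s^{n+1}=\dim\Kac_s[n]=\pp(n)-\pp(n-s-1).
\]
\end{thm}

\begin{thm}\label{thm:corr}
For all $s$ and $n$, choose any complement $E_{s,n}$ of $\sF_s^{n+1}$ in $\sF_s^n$. For small $\delta$ there are linear isomorphisms $\Phi_\delta\colon\Kac_s[n]\to E_{s,n}$, with all singular values $\delta^{-e_s-n+o(1)}$, such that
\[
\lim_{\delta\to0}\big\langle\Phi_\delta(v_1)(x_1)\cdots\Phi_\delta(v_p)(x_p)\big\rangle_\omega^\delta=\frac{\nu^{\ell(\omega)}}{G(x)}\,F_\omega(v_1,\dots,v_p;x)
\]
for all $v_i\in\Kac_{s_i}[n_i]$, all $x_1<\dots<x_p$ and all admissible $\omega$.
\end{thm}

\subsection{Approximation by finite rank}

Fix $s$ and $N$, and write $e=e_s$. Let $D$ be the operator on $\Kac_s^{\le N}$ which equals $e+n$ at level $n$. Put $b(\sigma)=\sum_{n\le N}a_n(\sigma)/m(\sigma)$, so that $b(\lambda\sigma)=\lambda^Db(\sigma)$.

\begin{lem}\label{lem:rank}
There are a constant $C$ and, for large $r$, linear maps $v_r$ from the fields supported in $B_r$ to $\Kac_s^{\le N}$, with the following properties. The terms $o(1)$ refer to $r\to\infty$, and they are uniform in $O$ and locally uniform in $\eps\in(0,1]$.
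\begin{description}
\item[(a)] $|v_r(O)|\le C|O|_r$.
\item[(b)] $|O|_{r/\eps}\le C|\eps^Dv_r(O)|+\big(C\eps^{e+N+1}+o(1)\big)|O|_r$.
\item[(c)] $v_{r/\eps}(O)=\eps^Dv_r(O)+o(1)|O|_r$. The maps $v_r$ for two values of $N$ agree on their common levels, up to $o(1)|O|_r$.
\item[(d)] $v_r$ has a linear right inverse $S_r$ with $|S_rv|_r\le C|v|$.
\end{description}
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:flower} with $\eta=4^{-e-N-2}$. Let $J$ be the first $j\ge0$ for which the outward flower from $B_{4^jr}$ is good, and let $\sigma_J$ be the resulting state. Define
\[
v_r(O)=\phi\big[O\;b(\sigma_J/r)\big],
\]
where $b=0$ if two legs have been joined. Given the tiles in $B_r$, the law of $(J,\sigma_J)$ depends only on $\pi_r$. Hence the signed law of $\sigma_J$ under $O\,d\phi$ has total variation at most $\eta^j|O|_r$ on $\{J=j\}$. On this event, $|b(\sigma_J/r)|\le C4^{j(e+N)}$, by compactness and scaling. This proves (a).

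For (b), we may assume that $\eps$ is small. Let $R=r/\eps$, and let $f$ be a function of $\pi_R$ with $|f|\le1$ and $f(\dagger)=0$. Let $J'$ be the first $j'\geq0$ for which the inward flower from $B_{4^{-j'}R}$ is good, and let $\tau$ be the resulting test. Once its exterior is revealed, $f(\pi_R)$ is a function $f_\tau(\omega)$ of the pairing $\omega$ of the legs and the marked points of $\tau$.

Fix a small constant $\eps_0$, and let $k$ be the largest integer with $4^k\eps\le\eps_0$. If $J+J'\ge k$, then for some $i$ the first $i$ inner and the first $k-i$ outer half-annuli are all bad. These are disjoint. So this event contributes at most
\[
(k+1)\,\eta^k\,|O|_r\le C\eps^{e+N+1}|O|_r
\]
to $\phi[Of(\pi_R)]$.

If $j+j'<k$, the two flowers are far apart. The event $\{J=j,J'=j'\}$ contributes
\[
\sum_\tau\phi[\tau]\;\sum_\sigma\phi[O;\sigma]\;\sum_\omega f_\tau(\omega)\,\frac{\phi_\tau[\sigma,\omega]}{\phi[\sigma]},
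\]
where the sums run over the outcomes of the two explorations. The last ratio depends on the inner configuration only through the state it induces. By Proposition~\ref{prop:rn} and Theorem~\ref{thm:ope}(c), it equals
\[
\frac{\nu^{\ell(\omega)}}{G(\tau/R)}\,F_\omega\big(\eps^Db(\sigma/r);\tau/R\big)+O\big((4^{j+j'}\eps)^{e+N+1}\big)+o(1).
\]
Both errors are uniform, because rescaled good flowers form a precompact family. For fixed $\eps$ only finitely many pairs $(j,j')$ occur, and each has weight at most $\eta^{j+j'}|O|_r$. By the choice of $\eta$, the errors sum to $(O(\eps^{e+N+1})+o(1))|O|_r$.

The level $n$ part of the main term is $O((4^{j+j'}\eps)^{e+n})$. For $j+j'\ge k$, this is $O((4^{j+j'}\eps)^{e+N+1})$. We may therefore sum the main term over all $j,j'\ge0$ at the same cost. The sum then factorizes, and we obtain
\[
\phi[Of(\pi_R)]=\Lambda_f\big(\eps^Dv_r(O)\big)+\big(O(\eps^{e+N+1})+o(1)\big)|O|_r,
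\]
where $\Lambda_f$ is a linear functional of norm at most $C$. Taking the supremum over $f$ proves (b).

Now fix a test $\tau$ with polygonal boundary, and approximate it on the lattice at scale $r/\eps$. The same argument, without the inward exploration, gives
\begin{equation}\label{eq:test}
\phi_\tau[O;\omega]=\frac{\nu^{\ell(\omega)}}{G(\tau)}F_\omega\big(\eps^Dv_r(O);\tau\big)+\big(O(\eps^{e+N+1})+o(1)\big)|O|_r .
\end{equation}
Here Lemma~\ref{lem:mix} bounds the density of $\pi_r$ under $\phi_\tau$ with respect to $\phi$. By Theorem~\ref{thm:ope}(b), finitely many such pairs $(\tau,\omega)$ separate the points of $\Kac_s^{\le N}$. Place them at scale $r/(\eps\eps')$, and apply \eqref{eq:test} at both radii $r$ and $r/\eps$. For $w=v_{r/\eps}(O)-\eps^Dv_r(O)$, we get
\[
(\eps')^{e+N}|w|\le|(\eps')^Dw|\le\big(C(\eps')^{e+N+1}+o(1)\big)|O|_r .
\]
Letting $r\to\infty$ and then $\eps'\to0$ proves the first claim of (c). The second follows in the same way.

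For (d), use Theorem~\ref{thm:ope}(d) to choose states $\sigma^1,\sigma^2,\dots$ such that the $b(\sigma^i)$ form a basis. By scaling and continuity, we may take each hull to be a polygonal region in $B_{1/2}$, resting on an interval around the origin, with the marked points on its upper boundary. For large $r$, an approximation of $r\sigma^i$ is induced by a configuration on its hull. To construct it, draw the caps and $s$ lines from the legs as disjoint curves, color the complementary regions alternately primal and dual, and open all diagonals of the color of each region.

Let $O^i$ be the indicator of this configuration, divided by its probability. Then $|O^i|_r\le1$. Compare \eqref{eq:test} with \eqref{eq:rnlimit} and Theorem~\ref{thm:ope}(c), as in the proof of (c). This gives $v_r(O^i)\to b(\sigma^i)$, and (d) follows.
\end{proof}

\subsection{Iteration over scales}

Let $C\geq 1$ be the constant of Lemma~\ref{lem:rank}. Fix $\eps\le1/16$ with $2C\eps^{1/2}\le1$, and put
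\[
r_k=\eps^{-k},\qquad X_k=v_{r_k}(O),\qquad Y_k=|O|_{r_k},\qquad\lambda=\eps^{e+N+1/2}.
\]
By (b) and (c) of the lemma, for all large $k$ and all $O$ supported in $B_{r_k}$,
\begin{equation}\label{eq:rec}
X_{k+1}=\eps^DX_k+o(1)Y_k,\qquad\qquad Y_{k+1}\le C|X_{k+1}|+\lambda Y_k .
\end{equation}
Call $O$ \emph{visible at step $k$} if $Y_k<4C|X_k|$. If $O$ is visible at step $k$, and $k$ exceeds a threshold $k_0$ independent of $O$, then $|X_{k+1}|\ge\frac12\eps^{e+N}|X_k|$. It follows that
\[
Y_{k+1}\le(C+8C\eps^{1/2})|X_{k+1}|\le3C|X_{k+1}| .
\]
So a field that is visible at one step $k\ge k_0$ is visible at all later steps. We then call it \emph{visible}.

\begin{lem}\label{lem:iter}
If $O$ is not visible, then $|O|_r=O(r^{-e-N-1/4})$. If $O$ is visible, there is $n\le N$ such that, as $r\to\infty$,
\begin{equation}\label{eq:level}
|O|_r\asymp|v_r(O)|=r^{-e-n+o(1)},\qquad\operatorname{dist}\big(v_r(O),\Kac_s[n]\big)=o\big(|v_r(O)|\big).
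\end{equation}
These estimates are uniform on the unit sphere of any finite-dimensional space whose non-zero elements are all visible with the same $n$.
\end{lem}

\begin{proof}
If $O$ is not visible, then \eqref{eq:rec} gives $Y_{k+1}\le\frac14Y_{k+1}+\lambda Y_k$ for large $k$. Hence $Y_{k+1}\le2\lambda Y_k\le\eps^{e+N+1/4}Y_k$, which proves the first claim.

If $O$ is visible, then $X_{k+1}=\eps^DX_k+o(|X_k|)$. For $j<N$, let $\rho_k^j$ be the norm of the part of $X_k$ of level at most $j$, divided by the norm of the rest. The map $\eps^D$ multiplies this ratio by at least $16$. Thus, for every $\zeta\in(0,1)$ and all $k$ beyond a threshold depending only on $\zeta$, a field visible at step $k$ satisfies
\begin{equation}\label{eq:cone}
\rho_k^j\ge\zeta\quad\Longrightarrow\quad\rho_{k+1}^j\ge\min(2\rho_k^j,1/\zeta).
\end{equation}
Therefore $\rho_k^j$ tends to $0$ or to $\infty$. Let $n$ be the least $j$ with limit $\infty$, and let $n=N$ if there is none. Then $X_k/|X_k|$ approaches $\Kac_s[n]$, and $|X_{k+1}|/|X_k|\to\eps^{e+n}$. This is \eqref{eq:level} along $(r_k)$. Intermediate radii are covered by Lemma~\ref{lem:rank}(a) and (c).

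For the uniformity, the fields visible at step $k$ form open sets that increase with $k$. By compactness, all fields on the sphere are visible at a common step. The same argument applies to the condition $\rho_k^n>1$, and then \eqref{eq:cone} gives $\rho_k^n\to\infty$ uniformly. For $j<n$, we have $\rho_k^j<\zeta$ beyond the threshold, since otherwise \eqref{eq:cone} would prevent $\rho_k^j\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dim}}

Apply Lemma~\ref{lem:iter} for every $N$. Either $\Delta(O)=h_s+n$ for some $n$, or $|O|_r$ decays faster than every power of $r$. The fields that are visible for a given $N$ are exactly those outside $\sF_s^{N+1}$.

By Lemma~\ref{lem:rank}(d), for large $k$ all non-zero fields in the image of $S_{r_k}$ are visible. Hence $\sF_s^{N+1}$ has codimension at least $\dim\Kac_s^{\le N}$.

Conversely, let $E$ be a finite-dimensional space with $E\cap\sF_s^{N+1}=0$. By compactness, its non-zero elements are all visible at a common step $k$. Then $v_{r_k}$ is injective on $E$, so that $\dim E\le\dim\Kac_s^{\le N}$. The codimension therefore equals $\dim\Kac_s^{\le N}$ for every $N$, and the theorem follows. \qed

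\subsection{Proof of Theorem~\ref{thm:corr}}

Take $N=n$, and map $O\in E_{s,n}$ to the level $n$ part of $v_{1/\delta}(O)$. By Lemma~\ref{lem:iter}, this map is injective for small $\delta$, with singular values $\delta^{e_s+n+o(1)}$. By Theorem~\ref{thm:dim}, it is bijective. Let $\Phi_\delta$ be its inverse.

Put $O_i=\Phi_\delta(v_i)$. Now choose $N>\sum_i(e_{s_i}+n_i)$, and let $r=\eps/\delta$, with $\eps$ small. By Lemmas~\ref{lem:rank}(c) and~\ref{lem:iter}, as $\delta\to0$,
\begin{equation}\label{eq:sizes}
\eps^Dv_r(O_i)\longrightarrow v_i,\qquad\qquad\limsup|O_i|_r\le C\eps^{-e_{s_i}-n_i},
\end{equation}
where $C$ does not depend on $\eps$.

Around each point $x_i^\delta$, explore the first good outward flower from radius $r$, and call its index $J_i$. We argue as for \eqref{eq:test}. The event that $4^{J_i}\eps>\eps_0$ for some $i$ contributes $O(\eps^{N+1})\prod_i|O_i|_r$. On its complement, we apply Proposition~\ref{prop:rn} and Theorem~\ref{thm:ope}(c) with $\eps_i=4^{J_i}\eps$. Summing over the flowers gives
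\[
\Big\langle\prod_iO_i(x_i)\Big\rangle_\omega^\delta=\frac{\nu^{\ell(\omega)}}{G(x)}F_\omega\big(\eps^Dv_r(O_1),\dots,\eps^Dv_r(O_p);x\big)+\big(O(\eps^{N+1})+o(1)\big)\prod_i|O_i|_r .
\]
By \eqref{eq:sizes} and the choice of $N$, the main term has the asserted limit as $\delta\to0$, and the error is then $O(\eps)$. Letting $\eps\to0$ concludes the proof. \qed

\subsection{Boundary arm events}

Let $\mathsf p_s(r)=\phi[\pi_r\ne\dagger]$ be the probability that all $s$ strands from the legs exit $B_r$.

\begin{cor}\label{cor:arms}
There are positive numbers $\lambda_s(\delta)\asymp\mathsf p_s(1/\delta)=\delta^{e_s+o(1)}$ such that, for all admissible $\omega$,
\[
\lim_{\delta\to0}\frac{\phi_x[\text{the strands pair the legs as in }\omega]}{\lambda_{s_1}(\delta)\cdots\lambda_{s_p}(\delta)}=\frac{\nu^{\ell(\omega)}}{G(x)}\,F_\omega(x).
\]
The function $F_\omega$ is analytic and non-zero, and it satisfies the Benoit \& Saint-Aubin PDE of order $s_i+1$ at each $x_i$. For irrational $\kappa$, it is a constant multiple of the solution indexed by $\omega$ in \cite{Pel}.
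\end{cor}

\begin{proof}
Every field satisfies $|O|_r\le\|O\|_\infty|1|_r$, and $|1|_r=\mathsf p_s(r)$. Since some field has dimension $h_s$, so does the constant field. Apply Theorem~\ref{thm:corr} with $E_{s,0}$ the constants, and define $\lambda_s(\delta)$ by $\Phi_\delta(\mathbf 1_s)=1/\lambda_s(\delta)$. Its size is given by \eqref{eq:level}. It is positive, because $a_0(\sigma)$ is a non-negative multiple of $\mathbf 1_s$ by Theorem~\ref{thm:ope}(c).

On the frame $x$, the relation $\chi^{(i)}_{s_i}F_\omega=0$ is the Benoit \& Saint-Aubin PDE. For irrational $\kappa$, the solution of \cite{Pel} is, up to a constant, the same fusion limit as in Theorem~\ref{thm:ope}(a); see \cite[Corollary~5.7]{Pel}.
\end{proof}

\appendix
\section{Kac modules inside Fock modules}\label{app}

In this appendix, we derive the fact about Fock modules used in Section~\ref{sec:cont} from the structure theory of Feigin and Fuchs \cite{FF,IK}; compare also \cite{MRR}.

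\begin{lem}\label{lem:fock}
For the action \eqref{eq:fock} on $\bR[t_1,t_2,\dots]$, the annihilator $I$ of $1$ equals $U(\nn)\chi_s$.
\end{lem}

\begin{proof}
The operators \eqref{eq:fock} are the lowering operators of a Fock module with central charge $c$ and highest weight $h_s$. Thus $I$ is a submodule of the Verma module. As a polynomial in $s$, the determinant of $P\mapsto P\cdot1$ at level $n$ is a non-zero multiple of
\[
\prod_{k,l\ge1,\ kl\le n}\big(\theta(s+1-l)+k-1\big)^{\pp(n-kl)},
\]
and $\dim I_n$ is at most its order of vanishing. Put $d=s+1$. The factor with $(k,l)=(1,d)$ vanishes. If $\theta=a/a'$ in lowest terms, so do the factors with $(k,l)=(1+ja,d+ja')$ for $j\ge1$. No other factor vanishes.

Hence $I$ begins at level $d$, and so it contains $\chi_s$. It agrees with $U(\nn)\chi_s$ at all levels if $\theta$ is irrational, and at all levels below $(1+a)(d+a')$ otherwise.

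In the rational case we have $a\ge2$, and the submodules of the Verma module are known. If $a'$ divides $d$, then $\Kac_s$ is irreducible. Otherwise $\Kac_s$ has exactly one non-zero proper submodule, which is generated at level $(ja-1)(ja'-d)$, where $j=\lceil d/a'\rceil$. This level is smaller than $(1+a)(d+a')$. In both cases, the image of $I$ in $\Kac_s$ is zero.
\end{proof}

\end{document}
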